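\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\cf{\hbox{\it cf.\ }}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\PSL}{PSL}

\begin{document}

\title[Linear systoles in dimensions four and six]
{Linear systoles in dimensions four and six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a manifold of bounded geometry, Betti numbers and systoles over a
finite field are at most linear in the volume. For surfaces, a linear
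Betti number forces a logarithmic systole. We show that in dimension
four the second Betti number and the 2-systole can both be linear, for
coefficients in $\Z/p$ twisted by a sign, with $p$ odd. In every
dimension $n\geq 6$ we obtain simply connected manifolds with linear
Betti numbers and systoles in all degrees from $3$ to $n-3$, for
constant coefficients and any prime, including $2$. The examples of
M.~Freedman and M.~Hastings required dimension eleven and lost a
polylogarithmic factor. The idea is to realize an arbitrary sparse
quantum code by gluing products of holed spheres. In dimension four,
an involution separates the code from the remaining homology.
\end{abstract}

\maketitle
\tableofcontents

\section{Logarithmic bound, systolic freedom, and main theorems}
\label{intro}

A hyperbolic surface of large genus has area proportional to its first
Betti number, and its systole is at most logarithmic in either
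quantity. P.~Buser and P.~Sarnak \cite{BS} proved a logarithmic bound
for the conformal systole as well. M.~Katz \cite{Ka} found that the
logarithm does not persist in dimension four: the conformal 2-systole
of the projective plane blown up at $n$ points can be as large as a
power of $n$. His hypothesis on the period map was removed by
M.~Hamilton \cite{Ha} and later proved by C.~Scaduto \cite{Sc}.

These four-dimensional results place no constraint on curvature or
volume. We ask how large the ordinary systoles can be when, as for
hyperbolic surfaces, the local geometry is bounded and the volume is
proportional to the Betti number.

A closed Riemannian manifold $X$ has {\em bounded geometry\/} if its
sectional curvatures lie in $[-1,1]$ and its injectivity radius is at
least~$1$. Let $p$ be a prime and $\F=\Z/p$. A {\em sign system\/} on
$X$ is a local system $L$ with fiber $\F$ and monodromy $\pm1$. For odd
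$p$, its homology is the anti-invariant, or Prym, part of the homology
of a double cover. Let $b_j(X;L)=\dim H_j(X;L)$, and let $\sys_j(X;L)$
be the infimum of the volumes of homologically nontrivial $j$-cycles.
If $X$ has bounded geometry and $b_j(X;L)\neq0$, then by
Lemma~\ref{ff},
\begin{equation}
\label{trivial}
b_j(X;L)\leq C\vol(X),\qquad \sys_j(X;L)\leq C\vol(X),
\end{equation}
where $C$ depends only on the dimension. Our main results say that the
two bounds are attained simultaneously, up to a constant.

\begin{theorem}
\label{four}
Let $p$ be an odd prime. There are $c>0$ and closed connected oriented
$4$-manifolds $X$ of bounded geometry and arbitrarily large volume,
each with a sign system $L$, such that
\[
b_2(X;L)\geq c\vol(X),\qquad \sys_2(X;L)\geq c\vol(X).
\]
\end{theorem}

\begin{theorem}
\label{six}
Let $p$ be any prime and let $n\geq6$. There are $c>0$ and closed
simply connected $n$-manifolds $X$ of bounded geometry and arbitrarily
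large volume such that
\[
b_j(X;\F)\geq c\vol(X),\qquad \sys_j(X;\F)\geq c\vol(X)
\]
for all $j$ with $3\leq j\leq n-3$.
\end{theorem}

In both theorems the product of complementary systoles is of order
$\vol^2$, whereas a systolic inequality would bound it by a multiple of
$\vol$. Dimension four is the lowest in which Theorem~\ref{four} can
hold, by Proposition~\ref{log}. The proofs, completed in
Section~\ref{end}, rest on the following realization theorem. Codes and
their parameters are defined in Section~\ref{idea}.

\begin{theorem}
\label{realize}
Consider a code over $\F$ of length $N$, dimension $k$, distance $d$
and weight at most $w$. There is a constant $C$, depending only on
$p$, $w$ and the dimension of the manifold below, such that the
following holds if $d>C$.
\begin{enumerate}
\item If $p$ is odd, there is a closed oriented $4$-manifold $X$ of
bounded geometry, with a sign system $L$, such that
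\[
\vol(X)\leq CN,\qquad b_2(X;L)=4k,\qquad \sys_2(X;L)\geq d/C.
\]
\item For all $a,b\geq2$ there is a closed oriented manifold $M$ of
dimension $a+b+2$ and bounded geometry such that, for $j=a+1$ and
$j=b+1$,
\[
\vol(M)\leq CN,\qquad b_j(M;\F)\geq k,\qquad \sys_j(M;\F)\geq d/C.
\]
\end{enumerate}
\end{theorem}

Stable systoles satisfy inequalities derived from cup products
\cite{BanK}, while integral systoles of dimension at least two do not
\cite{Gr,BKS,KS}. The first examples of systolic freedom modulo~$2$ are
due to M.~Freedman \cite{Fr}; the gain there is a power of a logarithm,
\cf \cite{FML}. L.~Guth and A.~Lubotzky \cite{GL} found hyperbolic
$4$-manifolds with linear second Betti number and with mod~$2$ systole
at least a small power of the volume. Power-law freedom for octonionic
hyperbolic manifolds is proved in \cite{FL}.

The closest earlier work is that of Freedman and Hastings \cite{FH}.
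From a code admitting a sparse lift to $\Z$, they build a simply
connected manifold of dimension at least $11$. They obtain mod~$2$
systoles of dimensions $4$ and $7$ which are linear in the volume up
to a polylogarithmic factor. E.~Portnoy \cite{Po} applied their
construction to the good codes of P.~Panteleev and G.~Kalachev
\cite{PK}. The polylogarithmic loss comes from killing the fundamental
group. Thus linear bounds in dimension at least $11$, without simple
connectivity, can be read off from \cite{FH} for sparsely liftable good
codes. Our contribution is to reach dimensions four and six, to
dispense with the lifting hypothesis, and to kill the fundamental group
at linear cost. In the opposite direction, H.~Alpert, A.~Balitskiy and
L.~Guth \cite{ABG} rule out power-law freedom modulo~$2$ in degree one,
and remark that their method says nothing about degrees two and three.

\begin{question}
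\label{constant}
Does Theorem~\ref{four} hold with constant coefficients? We do not
prove this, and the twist is essential to our argument. The invariant
homology of our double covers contains tori of bounded area, and we do
not know how to remove them.
\end{question}

\begin{question}
Can a linear systole be attained by a sequence of metrics on one fixed
manifold, such as $S^3\times S^3$?
\end{question}

Section~\ref{idea} recalls good codes and outlines the construction.
Section~\ref{systoles} gives a criterion for a large systole, and
Section~\ref{one} treats degree one. Section~\ref{integral} prepares the
code, and Section~\ref{fill} prepares the building blocks. The manifold
is assembled in Section~\ref{build} and its homology is computed in
Section~\ref{homology}. In Section~\ref{move} we move its cycles off
small sets. Sections~\ref{free} and~\ref{kill} contain the final
modifications needed for Theorems~\ref{four} and~\ref{six},
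respectively.

\section{Good codes and idea of proof}
\label{idea}

A {\em code\/} (more fully, a CSS quantum code) is a chain complex
\[
\F^{\mathcal Z}\xrightarrow{\ B\ }\F^{\mathcal Q}
\xrightarrow{\ A\ }\F^{\mathcal X},\qquad AB=0,
\]
with finite index sets. We call the elements $q\in\mathcal Q$
{\em qubits}, whatever the prime, and the elements $x\in\mathcal X$ and
$z\in\mathcal Z$ {\em checks}. Put
\[
E=\ker A/\im B,\qquad E^*=\ker B^T/\im A^T.
\]
The {\em length\/} is $N=|\mathcal Q|$ and the {\em dimension\/} is
$k=\dim E=\dim E^*$. The {\em distance\/} $d$ is the least number of
nonzero coordinates of a vector representing a nonzero class of $E$ or
of $E^*$. The {\em weight\/} is the largest number of nonzero entries in
a row or column of $A$ or $B$. The {\em Tanner graph\/} joins a qubit to
a check when the corresponding matrix entry is nonzero.

\begin{theorem}[Panteleev, Kalachev \cite{PK}]
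\label{PK}
For each prime $p$ there are $w$, $c>0$, and codes over $\F$ of weight
at most $w$ and arbitrarily large length $N$, with $k\geq cN$ and
$d\geq cN$.
\end{theorem}

For simple connectivity only, we need one feature of their
construction. The codes are lifted products, over a group
$G=\PSL_2(\Z/t)$ with $t$ prime and $|G|\leq N$, of two complexes of free
$\F G$-modules. These complexes have bounded rank, and the entries of
their differentials have bounded support. Consequently there are a
subset $S\subset G$ of bounded size and a map $\lambda$ from the
vertices of the Tanner graph to $G$, with fibers of bounded size, such
that
\begin{equation}
\label{label}
\lambda(v')\in S\lambda(v)\cup\lambda(v)S
\quad\text{whenever $v$ and $v'$ are adjacent.}
\end{equation}

We will also use the following standard fact, the cleaning lemma of
\cite{BT}.

\begin{lemma}
\label{clean}
If $I\subset\mathcal Q$ and $|I|<d$, then every class in $E$ or in $E^*$
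has a representative vanishing on $I$.
\end{lemma}

\begin{proof}
Let $u\in\ker A$. The restriction $u|_I$ lies in $(\im B)|_I$ provided
$u\cdot\xi=0$ for every $\xi\in\ker B^T$ supported in $I$. Such a $\xi$
lies in $\im A^T$, because $|I|<d$, and so $u\cdot\xi=0$. The case of
$E^*$ is symmetric.
\end{proof}

Freedman and Hastings represent a qubit by a sphere with one hole for
each check of one type. We use the {\em product\/} of two such spheres,
one for each type. Together with blocks for the checks, these products
form a closed manifold, which lies over a square complex $K$ with
generic fiber $S^a\times S^b$. Its homology has four parts, according to
the homology of the fiber. The parts belonging to $S^a$ and to $S^b$ are
$E$ and $E^*$, in degrees $a+1$ and $b+1$. The other two parts do not
see the code and may contain small cycles.

For $a,b\geq2$ the unwanted parts lie in other degrees. For $a=b=1$ all
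four meet in degree two. However, the map $-1$ of the fiber torus acts
by $-1$ on $E$ and $E^*$, and trivially on the unwanted parts. We arrange
for this map to extend to an involution of the whole $4$-manifold.

\section{Systoles and flexible cycles}
\label{systoles}

Homology has coefficients in $\F$ unless a sign system is indicated.
The constant system counts as a sign system. The volume of a Lipschitz
chain is the sum of the volumes of the simplices occurring in it with
nonzero coefficient. The letter $C$ denotes constants independent of
the length of the code, and the word ``bounded'' has the same meaning.

An $n$-manifold $X$ of bounded geometry has a triangulation with at most
$C\vol(X)$ simplices, each of diameter less than $1$ and uniformly
bi-Lipschitz to a standard simplex; see \cite{BDG} and
\cite[Theorem~1.1.1]{FH}.

\begin{lemma}
\label{ff}
The bounds \eqref{trivial} hold. Moreover, a $j$-cycle of volume $v$ is
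homologous to a simplicial cycle with at most $Cv$ simplices.
\end{lemma}

\begin{proof}
Every class has a simplicial representative, which gives
\eqref{trivial}. The second statement is the Federer--Fleming
deformation \cite{FF}, \cf \cite[Theorem~1.1.1]{FH}. Radial projections
from suitable points push the cycle into the $j$-skeleton, increasing
its volume by a bounded factor. A $j$-simplex can then have a nonzero
coefficient only if it is entirely covered.
\end{proof}

\begin{definition}
The pair $(X,L)$ is {\em $m$-flexible in degree $j$\/} if the map
$H_j(X\setminus Z;L)\to H_j(X;L)$ is onto whenever $Z$ is a union of at
most $m$ closed unit balls.
\end{definition}

\begin{lemma}
\label{criterion}
Let $X$ be a closed oriented $n$-manifold of bounded geometry. If
$(X,L)$ is $m$-flexible in degree $n-j$, then $\sys_j(X;L)\geq m/C$.
\end{lemma}

\begin{proof}
By Lemma~\ref{ff}, a $j$-cycle of volume less than $m/C$ is homologous
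to a cycle lying in at most $m$ unit balls. It therefore has zero
intersection number with every class in $H_{n-j}(X;L)$. Since
$L\otimes L$ is constant, it is null-homologous by Poincar\'e duality.
\end{proof}

A family of closed Riemannian manifolds has {\em finite local type\/}
if, for some $r>0$, each $r$-ball is isometric to a ball in one of
finitely many fixed compact models. After one rescaling, the whole
family has bounded geometry. All our families will have finite local
type, and we perform this rescaling without comment.

\section{The logarithmic bound in degree one}
\label{one}

Twisting the coefficients gives nothing new in degree one.

\begin{proposition}
\label{log}
Suppose $X$ is connected, has bounded geometry and large volume, and
$b_1(X;L)\geq c\vol(X)$. Then $\sys_1(X;L)\leq C\log\vol(X)$, where $C$
depends only on $c$ and the dimension.
\end{proposition}

\begin{proof}
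Triangulate $X$ as above, with $v$ vertices. Choose edges whose twisted
boundaries form a basis of the image of $\partial_1$; there are at least
$v-1$ of them. Add $b_1(X;L)$ further edges so that the twisted cycles of
the resulting graph $T$ map isomorphically onto $H_1(X;L)$. Then $T$ has
at least $(1+\delta)v$ edges, with $\delta>0$ depending only on $c$ and
the dimension.

Pass to a minimal nonempty subgraph with at least $1+\delta$ times as
many edges as vertices. It has no vertex of degree below two, and no
chain of more than $1/\delta$ vertices of degree two. So the number of
non-backtracking paths of length $R$ from a vertex grows exponentially
in $R$. If the $R$-ball has at most one independent cycle, this number is
$O(Rv)$. Hence a ball of radius $O(\log v)$ has two independent cycles.
Two edges outside a shortest-path tree of this ball, together with the
tree paths to their ends, form a graph of size $O(\log v)$ with more
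edges than vertices. This graph carries a nonzero twisted cycle, which
is nontrivial by the choice of $T$.
\end{proof}

In dimension at most three, any pair of complementary positive degrees
contains the degree one. Thus Theorem~\ref{four} has no analogue there.

\section{Integral codes and their square complexes}
\label{integral}

An {\em integral code\/} is a pair of integer matrices with $AB=0$. Its
length, dimension and distance are those of its reduction modulo $p$.
Its weight is the largest sum of the absolute values in a row or column.

Let $\Gamma$ be the graph on $\mathcal X\sqcup\mathcal Q\sqcup\mathcal Z$
with $|A_{xq}|$ edges between $x$ and $q$, and $|B_{qz}|$ edges between
$q$ and $z$. Edges of the first kind are denoted $e$, and those of the
second kind $f$. Their signs $\epsilon_e$ and $\epsilon_f$ are the signs
of the matrix entries, and their qubits are denoted $q(e)$ and $q(f)$.

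Give a path $(e,f)$ from $x$ to $z$ the sign $\epsilon_e\epsilon_f$. As
$AB=0$, the paths from $x$ to $z$ can be matched in pairs of opposite
sign. Matched paths pass through different qubits. Attaching a square
along each matched pair, we obtain a square complex $K$ with
$1$-skeleton $\Gamma$. Complexes of this kind are used in \cite{Gu,LLH}.
The {\em link\/} of a check is the graph whose vertices are the edges at
that check and whose edges are the squares at it.

\begin{definition}
\label{reduced}
An integral code with a matching is {\em reduced\/} if
\begin{enumerate}
\item the rows of $A$ are independent modulo $p$, and so are the columns
of $B$;
\item no column of $A$ and no row of $B$ is zero;
\item the link of each check is connected.
\end{enumerate}
\end{definition}

Freedman and Hastings conjecture that many sparse codes have no sparse
lift to $\Z$. We avoid the issue by changing the code slightly.
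Formula~\eqref{lift} is a truncated form of a construction of J.~Shamash
\cite{Sh}.

\begin{proposition}
\label{prepare}
Given a code of weight at most $w$ and distance $d>C$, there is a reduced
integral code of weight at most $C$, length at most $2N$, dimension $k$,
and distance at least $d$. The vertices of its graph $\Gamma$ map to
those of the original Tanner graph, with fibers of bounded size, so that
adjacent vertices go to vertices at distance at most two.
\end{proposition}

\begin{proof}
Delete dependent rows of $A$, so that $A$ is onto. Lift the entries of
$A$ and $B$ to integers in $[0,p)$. Then $AB=pD$ for an integer matrix
$D$ of bounded weight. Set
\begin{equation}
\label{lift}
\hat A=\begin{pmatrix}A&-pI\end{pmatrix},\qquad
\hat B=\begin{pmatrix}B&pI\\ D&A\end{pmatrix}.
\end{equation}
Then $\hat A\hat B=0$ over $\Z$, and the weight is at most some
$w'=w'(p,w)$. We assume $d>w'$.

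Modulo $p$, a pair $(u,v)$ is a cycle if and only if $Au=0$. Since $A$ is
onto, it is a boundary if and only if $u\in\im B$. A pair $(\xi,\eta)$ is
a cocycle if and only if $\eta=0$ and $B^T\xi=0$, and the coboundaries
are the pairs $(A^T\chi,0)$. Thus the dimension and the distance are
unchanged.

We now apply the following moves as long as possible.

If condition (1) fails, delete a dependent check. This changes neither
$E$ nor $E^*$.

If condition (2) fails at a qubit $q$, delete $q$. Suppose for instance
that column $q$ of $A$ vanishes. The basis vector at $q$ is then a cycle,
and it is a boundary modulo $p$ because $d>1$. Hence all cocycles vanish
at $q$, the dimension is unchanged, and the distance does not decrease.
The relation $AB=0$ persists.

If (1) and (2) hold, choose a matching. Suppose the link of a check $z$
is disconnected; the case of a check $x$ is symmetric. Each component of
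the link determines an integer vector, the signed sum of the qubits of
its edges. This vector lies in $\ker A$, since paths are matched within
components. Replace column $z$ by these vectors. Each has at most
$w'<d$ nonzero entries, so it lies in the old image of $B$ modulo $p$.
The image of $B$ modulo $p$ is therefore unchanged, and the columns have
become dependent. Delete a dependent one, which removes at least one
edge.

No move increases the weight. Each move decreases the number of edges,
or keeps it and decreases the number of vertices. So the process ends
with a reduced code. The last assertion of the proposition is visible
in \eqref{lift}, and it survives the moves because a check has at most
$w'$ descendants.
\end{proof}

\section{Holed spheres and their fillings}
\label{fill}

Let $a\geq1$. A {\em holed sphere\/} $P$ is $S^{a+1}$ with a nonzero
finite number of disjoint round open balls removed. It carries a metric
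which is a product near the boundary, and each boundary component is
identified isometrically with the unit sphere $S^a$.

When $a=1$, we center the holes on the equator and let $\tau$ be the
reflection in the equator. We require the metric to be invariant, and
$\tau$ to correspond to complex conjugation on each boundary circle.
Such an identification with $S^1$ can be chosen with either orientation.
Whenever $\tau$ is in use, $p$ is odd, and superscripts $\pm$ denote its
eigenspaces in homology.

\begin{lemma}
\label{filling}
Let $\Sigma$ be a closed connected oriented manifold obtained from holed
spheres by gluing their boundary components in pairs by the identity of
$S^a$.
\begin{enumerate}
\item If $a\geq2$, then $\Sigma$ bounds a simply connected manifold $U$
with homology only in degrees $0$ and $a$, such that
$H_a(\Sigma)\to H_a(U)$ is an isomorphism.
\item If $a=1$, then $\Sigma$ bounds a connected oriented $3$-manifold
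$U$ to which $\tau$ extends as an orientation-reversing involution, such
that
\[
H_1(U)^+=0,\qquad H_2(U)^-=0,
\]
and $H_1(\Sigma)^-\to H_1(U)^-$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case $\Sigma$ is a sphere or a connected sum of copies of
$S^1\times S^a$. Take for $U$ a ball or the corresponding boundary
connected sum of copies of $D^2\times S^a$.

In the second case, $R=\Sigma/\tau$ is a connected surface with nonempty
boundary. Cutting $\Sigma$ along the fixed curves of $\tau$ gives the
orientation double cover of $R$. Cap off the boundary of $R$ by discs and
one M\"obius band. The result is a closed surface $R\cup\Phi$, where
$\Phi$ is the union of the caps. It is a connected sum of $m\geq1$
projective planes.

Let $V$ be an oriented handlebody formed from two $3$-balls joined by $m$
handles $D^2\times[-1,1]$. Let $\tau$ interchange the balls, reversing
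orientation, and act on each handle by $-\mathrm{id}$. The quotient of a
handle is a cone, attached to the quotient ball along a disc. Hence
$V/\tau$ is contractible. The surface $\partial V/\tau$ is a sphere with
$m$ crosscaps, and $\partial V$ is its orientation double cover. Identify
$\partial V/\tau$ with $R\cup\Phi$.

Now fold the part of $\partial V$ lying over $\Phi$ by identifying $y$
with $\tau y$. Since $\tau$ is free on $\partial V$ and reverses its
orientation, the result is an oriented $3$-manifold $U$. The involution
descends to $U$, acting near the folded part as a reflection. The
boundary of $U$ is the orientation cover of $R$ folded along its
boundary, and this is $\Sigma$ with its involution.

We have $U/\tau=V/\tau$ and $p$ is odd. Hence $H_1(U)^+=0$ and
$H^1(U)^+=0$. Because $\tau$ reverses orientation, Lefschetz duality
interchanges the eigenspaces, so that
\[
H_2(U,\Sigma)^-\cong H^1(U)^+=0,\qquad
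H_2(U)^-\cong H^1(U,\Sigma)^+.
\]
The first formula gives the injectivity. The group in the second formula
vanishes because $H^1(U,\Sigma)$ injects into $H^1(U)$, as $\Sigma$ is
connected.
\end{proof}

The fixed point at the center of each handle is what allows the surface
$R$ to be nonplanar. This matters, since we have no control over the
planarity of the links of a code.

\section{The manifold $M(a,b)$}
\label{build}

Fix a reduced integral code of bounded weight. Let either $a,b\geq2$ or
$a=b=1$, and put $n=a+b+2$.

For each qubit $q$, let $P_q$ be an oriented holed $(a+1)$-sphere with one
hole for each edge $e$ at $q$. Identify the boundary of that hole with
$S^a$ by a map of degree $\epsilon_e$. Likewise, let $P'_q$ be a holed
$(b+1)$-sphere with one hole for each edge $f$ at $q$, identified with
$S^b$ with degree $\epsilon_f$.

For a check $z$, take one copy of $P_{q(f)}$ for each edge $f$ at $z$, and
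multiply its orientation by $\epsilon_f$. The holes of these copies
correspond to the paths $(e,f)$ ending at $z$. Glue them in pairs
according to the matching. Matched paths have opposite signs and the
link is connected, so we obtain a closed connected oriented manifold
$\Sigma_z$. Let $U_z$ be its filling from Lemma~\ref{filling}. Introduce
corners along the gluing spheres, so that the copies of $P_{q(f)}$ become
the faces of $U_z$.

In the same way, the copies of $P'_{q(e)}$ for the edges $e$ at a check
$x$ form a manifold $\Sigma_x$, with filling $U_x$.

Assign to each cell $\sigma$ of $K$ a product
$M_\sigma=M'_\sigma\times M''_\sigma$ as follows:
\begin{equation}
\label{table}
\begin{array}{c|c|c}
\sigma & M'_\sigma & M''_\sigma\\ \hline
\text{vertex } q & P_q & P'_q\\
\text{vertex } x & S^a & U_x\\
\text{vertex } z & U_z & S^b\\
\text{edge } e & S^a & P'_{q(e)}\\
\text{edge } f & P_{q(f)} & S^b\\
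\text{square} & S^a & S^b
\end{array}
\end{equation}
We call the products assigned to vertices {\em blocks}. The faces of a
block are the products assigned to the edges at its vertex, and its
corners are those assigned to the squares there. All these inclusions
are products of inclusions of the factors.

Let $M=M(a,b)$ be the result of gluing the blocks along their faces. Each
face lies in two blocks. Each corner lies in four, arranged cyclically
as $q,x,q',z$. Thus $M$ is a closed $n$-manifold.

The manifold $M$ is orientable. Indeed, the product orientations of the
two blocks containing the face $M_e$ both induce on it $\epsilon_e$ times
its product orientation, up to a sign depending only on $a$ and $b$. So
one choice of sign orients all the blocks of type $x$ compatibly with the
qubit blocks. The same holds for the blocks of type $z$.

Since the weight is bounded, only finitely many holed spheres and
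manifolds $\Sigma$ occur. Fix one filling for each $\Sigma$. Give it a
metric which extends the metrics of its faces and is a product near
faces and corners, the faces meeting at right angles. The product
metrics on the blocks then fit together to a smooth metric on $M$. The
resulting family has finite local type. By Definition~\ref{reduced}(1)
there are at most twice as many checks as qubits, so
\begin{equation}
\label{volume}
\vol(M)\leq CN.
\end{equation}

When $a=b=1$, choose all metrics $\tau$-invariant and let $\tau$ act on
both factors of each block. This defines an isometric involution of
$M(1,1)$. It preserves orientation, since it reverses the orientation of
each factor.

\section{Homology of $M(a,b)$}
\label{homology}

Let $u\in\ker A$, and choose interior points $y_q\in P'_q$. The boundary of
the chain $\sum_q u_q\,P_q\times\{y_q\}$ consists of spheres
$S^a\times\{y\}$ in the blocks $S^a\times U_x$. In the block of $x$ their
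total coefficient is $(Au)_x=0$. As $U_x$ is connected, they bound the
product of $S^a$ with a $1$-chain in $U_x$. Adding these chains, we obtain
an $(a+1)$-cycle $\alpha(u)$. It lies in the blocks of the qubits with
$u_q\neq0$ and of the checks adjacent to them.

Symmetrically, $\xi\in\ker B^T$ gives a $(b+1)$-cycle $\beta(\xi)$. When
$a=b=1$, we replace both cycles by their images under $(1-\tau)/2$.

\begin{proposition}
\label{H}
The cycles $\alpha(u)$ and $\beta(\xi)$ induce the following isomorphisms.
\begin{enumerate}
\item Let $a,b\geq2$. In the range of degrees from $3$ to $n-3$, the
homology of $M$ is the direct sum of $E$, placed in degree $a+1$, and
$E^*$, placed in degree $b+1$.
\item Let $a=b=1$. Then $H_2(M)^-\cong E\oplus E^*$.
\end{enumerate}
\end{proposition}

Let $\A$ be the cellular chain complex of $K$ with coefficient groups
$H_a(M'_\sigma)$:
\[
\A_i=\bigoplus_{\dim\sigma=i}H_a(M'_\sigma),\qquad i=0,1,2.
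\]
Its differential is the signed sum of the maps induced by inclusion. For
$a=1$ we take anti-invariant parts; this affects only the groups
$H_1(U_z)$. Define $\B$ in the same way from $H_b(M''_\sigma)$.

\begin{lemma}
\label{row}
We have $H_1(\A)\cong E$ and $H_1(\B)\cong E^*$. If $a,b\geq2$, the
complexes $\A$ and $\B$ have no other homology.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $\A$. The cells $q$, $x$ and $e$ span a
subcomplex
\[
\A':\qquad\bigoplus_e\F\longrightarrow
\bigoplus_qH_a(P_q)\oplus\bigoplus_x\F.
\]
The group $H_a(P_q)$ is generated by the boundary spheres, with the single
relation $\sum_{q(e)=q}\epsilon_e\,e=0$. Writing
$\iota(u)=\sum_e\epsilon_eu_{q(e)}\,e$, we find
\[
H_1(\A')=\iota(\ker A),\qquad H_0(\A')\cong\coker A=0.
\]

The quotient $\A/\A'$ is the direct sum, over the checks $z$, of the
complexes
\begin{equation}
\label{local}
\bigoplus_{\text{squares at }z}H_a(S^a)\longrightarrow
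\bigoplus_{f\text{ at }z}H_a(P_{q(f)})\longrightarrow H_a(U_z).
\end{equation}
Compare \eqref{local} with the Mayer--Vietoris sequence of $\Sigma_z$,
using anti-invariant parts if $a=1$. The first map has kernel
$H_{a+1}(\Sigma_z)=\F$. Its cokernel is $H_a(\Sigma_z)$ for $a\geq2$, and
$H_1(\Sigma_z)^-$ for $a=1$. By Lemma~\ref{filling}, the complex
\eqref{local} is exact in the middle, and also on the right if $a\geq2$.

The fundamental class of $\Sigma_z$ is $\sum_f\epsilon_f[P_{q(f)}]$. So the
connecting map $H_2(\A/\A')\to H_1(\A')$ sends it, up to sign, to
\[
\sum_{f\text{ at }z}\epsilon_f\sum_{q(e)=q(f)}\epsilon_e\,e=\iota(Bz).
\]
The long exact sequence now gives $H_1(\A)\cong\ker A/\im B$ and
$H_2(\A)\cong\ker B=0$. For $a\geq2$ it also gives $H_0(\A)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{H}]
Insert product collars between the blocks. This presents $M$ as the union
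of the pieces $M_\sigma\times[0,1]^{\dim\sigma}$. Filtering by
$\dim\sigma$, we get a spectral sequence converging to $H_*(M)$, whose
first page has the entry
\[
\bigoplus_{\dim\sigma=i}H_j(M_\sigma)
\]
in column $i$ and row $j$. There are only three columns. Hence column $1$
is unaffected by differentials from the second page on.

Suppose $a,b\geq2$. The first factors in \eqref{table} have homology only
in degrees $0$ and $a$, and the second factors only in degrees $0$ and $b$.
By the K\"unneth formula, the first page consists of row $0$, the complex
$\A$ in row $a$, the complex $\B$ in row $b$, and row $a+b$. Row $0$
contributes to total degrees at most $2$. Row $a+b$ contributes to total
degrees at least $n-2$. Lemma~\ref{row} gives assertion (1).

Suppose $a=b=1$. The involution preserves the filtration, and we pass to
the anti-invariant part of the spectral sequence. Row $0$ vanishes, since
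each $M_\sigma$ is connected. Row $1$ is $\A\oplus\B$. The remaining entry
of total degree two is the sum of the groups $H_2(M_\sigma)^-$ over the
blocks, and these vanish. For a qubit block,
\[
H_2(P_q\times P'_q)=H_1(P_q)\otimes H_1(P'_q)
\]
is invariant, as $\tau=-1$ on both factors. For a check block,
Lemma~\ref{filling} gives
\[
H_2(U\times S^1)^-=H_2(U)^-\oplus\bigl(H_1(U)^+\otimes H_1(S^1)\bigr)=0.
\]
Thus $H_2(M)^-\cong H_1(\A)\oplus H_1(\B)$, which is assertion (2).

In both cases $\alpha(u)$ lies in the first step of the filtration, and
its image in column $1$ is $\pm\iota(u)$. So $\alpha(u)$ represents the
class corresponding to $[u]\in E$. The same applies to $\beta(\xi)$.
\end{proof}

\section{Moving cycles off small sets}
\label{move}

\begin{proposition}
\label{flex}
Let $Z\subset M$ be contained in a union of at most $d/C$ unit balls. Then
each of the homology classes described in Proposition~\ref{H} is
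represented by a cycle disjoint from $Z$.
\end{proposition}

\begin{proof}
Let $I$ be the set of qubits $q$ such that $Z$ meets the block of $q$ or
the block of a check adjacent to $q$. A unit ball meets boundedly many
blocks, and a check is adjacent to boundedly many qubits. So $|I|<d$ if
$C$ is large enough.

By Proposition~\ref{H} and Lemma~\ref{clean}, the given class is
represented by $\alpha(u)$, by $\beta(\xi)$, or by their sum, with $u$ and
$\xi$ vanishing on $I$. These cycles lie in the blocks of qubits outside
$I$ and of checks adjacent to such qubits. None of these blocks meets $Z$.
\end{proof}

For $a,b\geq2$, the manifold $M$ is thus $(d/C)$-flexible in all degrees
from $3$ to $n-3$. By Lemma~\ref{criterion}, its systoles in degrees $a+1$
and $b+1$ are at least $d/C$. Together with Propositions~\ref{prepare}
and~\ref{H} and inequality~\eqref{volume}, this proves
Theorem~\ref{realize}(2).

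\section{Making the involution free}
\label{free}

We now prove Theorem~\ref{realize}(1). Let $M=M(1,1)$. Since $\tau$
preserves orientation, its fixed set consists of surfaces and isolated
points. It acts by $-1$ on normal spaces of even dimension, and therefore
preserves their local orientations. By the Thom isomorphism, every
invariant open set $Y\subset M$ satisfies
\begin{equation}
\label{thom}
H_*(Y,Y\setminus\Fix\tau)^-=0,
\quad\text{and so}\quad
H_*(Y\setminus\Fix\tau)^-\cong H_*(Y)^-.
\end{equation}

Our family has finite local type equivariantly. Hence $\Fix\tau$ has a
tubular neighborhood $\nu$ of a fixed radius $r$. Let $M^\circ$ be the
complement of its interior. By \eqref{thom},
\[
H_*(M^\circ)^-\cong H_*(M)^-,\qquad
H_*(\partial M^\circ)^-\cong H_*(\Fix\tau)^-=0.
\]
Using a fixed cutoff function of the distance to $\Fix\tau$, make the
metric of $M^\circ$ a product near its boundary. This preserves
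invariance and finite local type.

Let $\tilde X$ be the double of $M^\circ$. The involution acts on
$\tilde X$ freely, preserving orientation. Put $X=\tilde X/\tau$, and let
$L$ be the sign system of this double cover. Then $\vol(X)\leq CN$. The
Mayer--Vietoris sequence gives
\begin{equation}
\label{double}
H_2(X;L)=H_2(\tilde X)^-\cong H_2(M^\circ)^-\oplus H_2(M^\circ)^-,
\end{equation}
and this has dimension $4k$ by Proposition~\ref{H}.

Let $Z\subset X$ be a union of $m$ closed unit balls. Lift $Z$ to
$\tilde X$ and fold the two halves onto $M^\circ$, obtaining an invariant
set $Z_1\subset M$. Let $Z_2$ be the closed $2r$-neighborhood of $Z_1$. It
lies in at most $Cm$ unit balls of $M$.

If $m\leq d/C$ for a sufficiently large $C$, then
Proposition~\ref{flex} shows that $Y=M\setminus Z_2$ carries all of
$H_2(M)^-$. By \eqref{thom}, so does $Y\setminus\Fix\tau$. Pushing a cycle
radially out of $\nu$ moves it by at most $r$. Hence $M^\circ\setminus Z_1$
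carries all of $H_2(M^\circ)^-$. By \eqref{double}, the pair $(X,L)$ is
$(d/C)$-flexible in degree two. Lemma~\ref{criterion} gives
$\sys_2(X;L)\geq d/C$, as required.\qed

\section{Killing the fundamental group in linear volume}
\label{kill}

In \cite{FH} the fundamental group is killed for an arbitrary code, at a
polylogarithmic cost. We use the structure \eqref{label} instead, together
with the following theorem of J.~Mennicke \cite{Me}, \cf \cite{BM}. The
group $\Lambda=\PSL_2(\Z[\frac12])$ is finitely presented, and for every
odd prime $t$,
\begin{equation}
\label{mennicke}
\PSL_2(\Z/t)=\Lambda/\langle\!\langle\gamma^t\rangle\!\rangle,\qquad
\gamma=\begin{pmatrix}1&1\\0&1\end{pmatrix}.
\end{equation}
Only one relator is long. It is a power, so it needs only one $2$-cell for
every $t$ vertices of the Cayley graph.

\begin{lemma}
\label{envelope}
Let $G=\PSL_2(\Z/t)$ and $S\subset G$. There is a simply connected
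$2$-complex $\Delta$ whose vertices include $G$, and which contains edges
from $g$ to $sg$ and to $gs$ for all $g\in G$ and $s\in S$. It has at most
$C|G|$ cells, each $2$-cell has at most $C$ sides, and each vertex meets at
most $C$ cells. Here $C$ depends only on $|S|$.
\end{lemma}

\begin{proof}
Fix a finite presentation of $\Lambda$ with generating set $T\ni\gamma$.
For each $s\in S\sqcup T$ and $g\in G$, take a {\em left\/} edge from $g$ to
$sg$ and a {\em right\/} edge from $g$ to $gs$. For each $g$ and each pair
$s,s'\in S\sqcup T$, attach a square with vertices $g$, $sg$, $sgs'$, $gs'$.

At each vertex, attach cells for the relators of $\Lambda$ along the left
$T$-edges. Attach also one disc along each $t$-cycle of left
$\gamma$-edges. By \eqref{mennicke}, the left $T$-edges and these cells form
a simply connected subcomplex $\Delta_0$ containing all the vertices.

Every other edge now defines an element of the fundamental group, and
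these elements generate it. The squares with left sides in $T$ show that
the element given by the right $s$-edge at $g$ is independent of $g$. Once
these boundedly many elements are killed, the squares with right sides in
$T$ show the same for the left $s$-edges. It therefore suffices to attach
boundedly many further discs. Each is attached along a loop made of one
edge and a simple path in $\Delta_0$, of total length at most $|G|$.

The long discs have total perimeter at most $C|G|$, and each vertex lies on
boundedly many of them. A disc of perimeter $\ell$ can be triangulated with
$O(\ell)$ triangles and bounded vertex degrees, by halving the perimeter in
successive rings. Triangulating the long discs in this way gives $\Delta$.
\end{proof}

\begin{proposition}
\label{surgery}
Let $n\geq6$. Starting from a code of Theorem~\ref{PK}, let $M$ be the
disjoint union of the manifolds $M(a,b)$ with $2\leq a\leq b$ and
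$a+b=n-2$. There is a closed simply connected $n$-manifold $X$ of bounded
geometry, with $\vol(X)\leq CN$, such that for $3\leq j\leq n-3$ we have
$H_j(X)\cong H_j(M)$ and $X$ is $(d/C)$-flexible in degree $j$.
\end{proposition}

\begin{proof}
Embed a copy of $\Gamma$ in each $M(a,b)$, with each vertex inside its block
and each edge crossing its face. Let $\Gamma_M$ be the union of these
copies. The blocks are simply connected and the faces are connected. By van
Kampen's theorem, every loop in $M$ is homotopic into $\Gamma_M$.

Proposition~\ref{prepare} and formula~\eqref{label} give a map from
$\Gamma_M$ to the complex $\Delta$ of Lemma~\ref{envelope}. It has bounded
fibers on vertices and sends edges to paths of bounded length. Its mapping
cylinder $\Delta'$ is simply connected and contains $\Gamma_M$. It has at
most $CN$ cells, with the same kind of local bounds as $\Delta$.

Add to $M$ one $n$-sphere for each vertex of $\Delta$. For each edge of
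$\Delta'$ outside $\Gamma_M$, join the corresponding pieces by a tube
$S^{n-1}\times[0,1]$, preserving orientability. The resulting connected
manifold contains the $1$-skeleton of $\Delta'$, which carries its
fundamental group. Represent the boundaries of the $2$-cells of $\Delta'$
by disjoint embedded circles, and perform surgery along them. We obtain a
simply connected manifold $X$.

Each circle visits boundedly many pieces, and each piece is visited by
boundedly many circles. Divide the circles into boundedly many groups so
that circles in one group are far apart, and treat one group at a time. At
each stage only finitely many local configurations occur. For each of them,
fix one framed circle, in general position with respect to the earlier
surgeries, and one metric on the result. The family of manifolds $X$ then
has finite local type, and $\vol(X)\leq CN$.

Surgeries on points and circles do not change homology in degrees $3$ to
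$n-3$. In these degrees a cycle of $M$ can be perturbed off the points and
arcs where the surgeries take place. It can then be pushed out of their
tubular neighborhoods, moving a bounded distance in all.

Given $m$ unit balls in $X$, consider their trace on the part of $M$ that
survives. A bounded neighborhood of this trace lies in at most $Cm$ unit
balls of $M$. Applying Proposition~\ref{flex} to this neighborhood shows
that $X$ is $(d/C)$-flexible.
\end{proof}

\section{Proof of main theorems}
\label{end}

\begin{proof}[Proof of Theorem~\ref{four}]
Apply Theorem~\ref{realize}(1) to the codes of Theorem~\ref{PK}. We obtain
$4$-manifolds $X$ with
\[
\vol(X)\leq CN,\qquad b_2(X;L)\geq4cN,\qquad\sys_2(X;L)\geq cN/C.
\]
By \eqref{trivial}, a component of $X$ with nonzero twisted second homology
has volume at least a fixed multiple of $N$. There are therefore boundedly
many such components. Keep the one with the largest twisted second Betti
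number. Its volume, its Betti number and its systole are all comparable
to $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{six}]
Let $X$ be the manifold of Proposition~\ref{surgery}, and let
$3\leq j\leq n-3$. The degree $j$ equals $a+1$ or $b+1$ for one of the
manifolds $M(a,b)$ used there. So $b_j(X)\geq k$ by Proposition~\ref{H}.
Since $X$ is $(d/C)$-flexible in degree $n-j$, Lemma~\ref{criterion} gives
$\sys_j(X)\geq d/C$. Finally, Theorem~\ref{PK} gives
\[
\min\{k,d\}\geq cN\geq\frac{c}{C}\vol(X),
\]
and $\vol(X)$ tends to infinity with $N$ by \eqref{trivial}.
\end{proof}

\end{document}
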